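# Strength and degree of spherical designs: the bound $t\le(9s+6)/5$, and sharp configurations have strength at most 11

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delsarte, Goethals and Seidel proved that a spherical $t$-design with $s$ distances satisfies $t\le 2s$. We prove that $t\le(9s+6)/5$ on every sphere and projective space of dimension at least two. Hence designs with $2s-t$ bounded have bounded strength, uniformly in the dimension. This solves a nonexistence problem posed by Bannai and Bannai. We also prove that a sharp configuration on a sphere of dimension at least two has $s\le6$ and $t\le 11$. The Leech lattice attains both bounds. The proofs use no computer calculation.

## 1. Introduction

Let $M$ be a sphere, or a projective space over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$, of real dimension at least 2. Let $X\subset M$ be finite with $|X|\ge2$. Its *degree* $s$ is the number of distances between distinct points. Its *strength* $t$ is the largest integer for which $X$ is a $t$-design.

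Always $t\le 2s$, and if $t\ge 2s-2$ then $X$ carries a $Q$-polynomial association scheme [DGS, Ho]. Spherical sets with $t\ge 2s-1$ are called *sharp configurations*. They attain the Levenshtein bound [Le] and are universally optimal [CK].

Bannai and Bannai [BB, §1] posed the problem of showing that spherical designs with $t$ close to $2s$ do not exist for large $t$. In [BB, §5] they ask for this in particular for antipodal designs with $t\ge 2s-3$. The circle must be excluded, because of the regular polygons.

### Previous results

- If $t=2s$, or if $t=2s-1$ and $X$ is antipodal, then $X\subset S^{d-1}$ is a *tight* design [DGS]. Bannai and Damerell [BD] proved that tight designs with $d\ge3$ have $t\in\{1,2,3,4,5,7,11\}$. For tight projective designs see [BH].
- For each fixed $d\geq 3$, the finiteness theorem of Martin and Williford [MW] bounds $s$ when $t\ge 2s-2$. The bound depends on $d$.
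- Boyvalenkov, Nozaki and Safaei [BNS] proved that spherical designs with $t\ge 2s-2$ and $s\ge3$ have rational inner products, except for the icosahedron.
- If the scheme is also $P$-polynomial and $s\ge3$, then $t\le 8$ by Suda [Su]. Lansdown, Martin, Munemasa, Suda and Tanaka [LMMST] recently improved this to $t\le5$.
- Boyvalenkov and Safaei [BS] treated sharp configurations with $s=3,4$ and $d\le1000$ by computer.

To my knowledge, no bound on $t$ independent of the dimension was known, even for $t=2s-1$.

### New results

**Theorem A.** *For every $X\subset M$,*
$$t\le \frac{9s+6}{5}.$$
*Equivalently, $s\le 5e+6$, where $e=2s-t$. Moreover, $t\ge 2s-2$ implies $s\le15$, and an antipodal spherical design with $t\ge 2s-3$ has $s\le16$.*

**Theorem B.** *A sharp configuration in $S^{d-1}$, $d\ge3$, has $s\le 6$ and $t\le 11$.*

Theorem B is best possible: the $196560$ minimal vectors of the Leech lattice have $s=6$ and $t=11$. We do not classify the sharp configurations with $s\le6$, and we do not claim that the constants in Theorem A are optimal.

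The arithmetic behind Theorem A is a statement about quadrature.

**Theorem C.** *Let $A,A'\in\frac12\mathbb Z$ be positive. Suppose a quadrature formula for the weight $(1-x)^{A-1}(1+x)^{A'-1}$ has positive coefficients and $n$ distinct rational nodes in $(-1,1)$, and is exact up to degree $2n-1-e$. Then $n\le (9e+13)/2$ if $A,A'\in\mathbb Z$, and $n\le 5e+5$ otherwise.*

### Method

We follow the strategy that Bannai, Kurihara and Nozaki [BKN] used for $m$-stiff configurations, which goes back to [BD]. Galois conjugation and a monotonicity property force quadrature nodes to be rational. A $p$-adic argument then shows that they cannot be.

In [BD] and [BKN] the nodes are the zeros of an explicit polynomial. Here the polynomial has $e$ unknown parameters. We therefore study the 2-adic position of its zeros through Stieltjes' electrostatic equations [Sz, §6.7], rather than through its coefficients. Each parameter adds one point charge, and each charge can support only a bounded number of rational nodes.

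For the electrostatics of quasi-orthogonal polynomials see [IW]. Sawa and Uchida [SU] used 2-adic discriminants to exclude certain rational quadrature formulas for the Hermite weight. Our count over discs and annuli is in the spirit of [St].

## 2. Rationality

We recall standard facts [DGS, Ho, Le]. Put $\tau(x,y)=\cos(\pi\operatorname{dist}(x,y)/\operatorname{diam}M)$. On a sphere this is the inner product, and we use that name in general.

The invariant probability measure on $M$ pushes forward under $\tau(x,\cdot)$ to a measure $\mu$ proportional to $(1-\tau)^\alpha(1+\tau)^\beta d\tau$. Here $\alpha=(\dim M-2)/2\ge0$ and $\beta\in\{\alpha,-\frac12,0,1,3\}$.

The reproducing kernel of the $j$-th space of harmonics is $G_j(\tau(x,y))$. The polynomials $G_j$ are orthogonal for $\mu$ and have rational coefficients. The dimensions $h_j=G_j(1)$ strictly increase, since
$$\frac{h_{j+1}}{h_j}=\frac{2j+\alpha+\beta+3}{2j+\alpha+\beta+1}\cdot\frac{j+\alpha+\beta+1}{j+\beta+1}\cdot\frac{j+\alpha+1}{j+1}>1 .$$
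The matrices $E_j=|X|^{-1}\big(G_j(\tau(x,y))\big)_{x,y\in X}$ satisfy $E_iE_j=\delta_{ij}E_j$ whenever $i+j\le t$.

The next proposition extends the argument of [BNS] to designs that need not carry an association scheme.

**Proposition 1.** *Let $e=2s-t$. If $s\ge 5e+1$, then all inner products of $X$ are rational.*

*Proof.* Let $\mathcal A$ be the space of complex $X\times X$ matrices whose $(x,y)$ entry depends only on $\tau(x,y)$. It consists of symmetric matrices and has basis $E_0,\dots,E_s$. Let $\mathcal E$ be the set of nonzero idempotents $E\in\mathcal A$ with $\mathcal AE\subset\mathbb CE$.

For distinct $E,E'\in\mathcal E$ we have $EE'=(E'E)^{\mathsf T}\in\mathbb CE'\cap\mathbb CE=0$. So $\mathcal E$ is linearly independent, and $|\mathcal E|\le s+1$. The set $\mathcal E$ contains $E_0,\dots,E_{s-e}$, whose ranks $h_0,\dots,h_{s-e}$ are distinct. It therefore has at most $e$ other elements.

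Let $\sigma\in\operatorname{Aut}(\mathbb C)$ act entrywise. It permutes $\mathcal E$ and preserves rank. If $\sigma$ moves some $E_j$ with $j\le s-e$, then $\sigma E_j$ is one of the other elements. Hence $\sigma$ moves at most $e$ of $E_0,\dots,E_{s-e}$.

Since $s-e\ge4e+1$, it follows that $\sigma$ fixes both members of one of the $e+1$ pairs $(E_0,E_1),\dots,(E_{2e},E_{2e+1})$. Call this pair $(E_j,E_{j+1})$. Write
$$G_jG_{j+1}=\sum_{l\le 2j+1}c_lG_l .$$
Then $c_1\ne0$, because $G_1G_j$ has degree exactly $j+1$ and so is not orthogonal to $G_{j+1}$.

The matrix $\sum c_lE_l$ is $|X|$ times the entrywise product of $E_j$ and $E_{j+1}$, so $\sigma$ fixes it. Every $E_l$ in the sum lies in $\mathcal E$, since $2j+1\le 4e+1$. By linear independence, $\sigma E_1$ is one of these $E_l$. Comparing ranks gives $\sigma E_1=E_1$. This holds for all $\sigma$, so $E_1$ is rational, and so are the inner products. ∎

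**Theorem C implies Theorem A.** We may assume $s\ge\max(7,5e+1)$, so the inner products are rational. Averaging over pairs of points of $X$ gives a quadrature formula for $\mu$. It has positive coefficients and is exact up to degree $t$. Its nodes are $1$ and the $s$ inner products of distinct points.

If $-1$ is not a node, apply the formula to multiples of $1-x$. This gives a formula as in Theorem C with $n=s$, $(A,A')=(\alpha+2,\beta+1)$ and the same $e$.

If $-1$ is a node, as it is for antipodal designs, apply the formula to multiples of $1-x^2$. This gives $n=s-1$ and $(A,A')=(\alpha+2,\beta+2)$, with $e-1$ in place of $e$.

Theorem C always gives $n\le5e+6$, and it gives $n\le15$ when $e\le2$. All three assertions follow. ∎

## 3. The equilibrium equations

Let $v$ be the valuation on $\overline{\mathbb Q}_2$ with $v(2)=1$.

An *equilibrium* is a finite set of *points* $b\in\mathbb P^1(\overline{\mathbb Q}_2)$ with *charges* $q_b\in\frac12\mathbb Z$. The points are divided into *nodes* and *sources*, subject to three conditions.

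1. Nodes lie in $\mathbb Q_2$ and have charge 2.
2. The sources and their charges are invariant under $\operatorname{Gal}(\overline{\mathbb Q}_2/\mathbb Q_2)$. The point $\infty$ is a source. The total charge of all points is 2. (A source may have charge 0.)
3. Every node $z$ satisfies
$$\sum_{b\ne z,\infty}\frac{q_b}{z-b}=0. \tag{1}$$

The *field* at $z$ of a set of points is the corresponding part of this sum.

We may change the coordinate by any element of $\mathrm{PGL}_2(\mathbb Q_2)$ that sends a source to $\infty$. This is clear for affine maps. For $z\mapsto1/z$ it follows from $(z^{-1}-b^{-1})^{-1}=z-z^2/(z-b)$ and $\sum_{b\ne z}q_b=0$.

**Proposition 2.** *Take a formula as in Theorem C with $e\le n$. There is a nonzero $T\in\mathbb Q[x]$ of degree at most $e$ such that the nodes $x_i$ of the formula are the nodes of an equilibrium with the following sources:*

- *charge $A$ at $1$ and charge $A'$ at $-1$;*
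- *charge $-1$ at each zero of $T$, counted with multiplicity;*
- *charge $2-2n-A-A'+\deg T$ at $\infty$.*

*Charges at coinciding sources are added.*

*Proof.* Normalize the weight to have mass 1. Its moments are rational, so the coefficients $\lambda_i$ of the formula are rational.

Put $L(x)=A(x+1)+A'(x-1)$. By integration by parts, $(x^2-1)p'+Lp$ has weighted integral zero for every polynomial $p$. Hence
$$\sum_i\lambda_i\big[(x_i^2-1)p'(x_i)+L(x_i)p(x_i)\big]=0\qquad(\deg p\le 2n-2-e).$$
Expanding at infinity, we get
$$\Phi(x):=\sum_i\lambda_i\left[\frac{x_i^2-1}{(x-x_i)^2}+\frac{L(x_i)}{x-x_i}\right]=O(x^{e-2n}).$$
So $\Phi=T/\prod_i(x-x_i)^2$ with $T\in\mathbb Q[x]$, $\deg T\le e$ and $T(x_i)\ne0$. Computing the logarithmic derivative of $(x-x_i)^2\Phi$ at $x_i$ in two ways gives
$$\frac{T'(x_i)}{T(x_i)}-\sum_{j\ne i}\frac2{x_i-x_j}=\frac{A}{x_i-1}+\frac{A'}{x_i+1}.$$
This is (1). ∎

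## 4. Three local lemmas

**Lemma 3.** *Let $B=c+2^j\mathbb Z_2$. Suppose that, at each node in $B$, the field of the points other than the nodes in $B$ has valuation at least $1-j$. Then $B$ contains at most two nodes. If it contains two, their difference has valuation $j$, and that field has valuation exactly $1-j$ at both.*

*Proof.* Choose distinct nodes $z_1,z_2\in B$ with $r=v(z_1-z_2)$ maximal. No third node $z_3$ has $v(z_1-z_3)=r$, since the residue field is $\mathbb F_2$ and we would get $v(z_2-z_3)>r$. So the field at $z_1$ of the other nodes in $B$ has valuation exactly $1-r$. By (1), $1-r\ge1-j$, and therefore $r=j$. The assertions follow. ∎

*Level $\ell$* is the set of points of valuation $\ell$. Its *inner charge* $Q$ is the total charge of the points of larger valuation, including $0$ if it is a point. To study a level $\ell\in\mathbb Z$, scale the coordinate so that $\ell=0$, and put
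$$I_m=\sum_{v(b)>0}q_bb^m,\qquad O_m=\sum_{v(b)<0,\ b\neq\infty}q_bb^{-m},\qquad R(z)=\sum_{m\ge1}(I_mz^{-m}-O_mz^m).$$
By Galois invariance, $I_m,O_m\in\mathbb Q_2$. For a node $z$ on the level, multiplying (1) by $z$ gives
$$Q+\sum_{v(b)=0,\ b\ne z}\frac{q_bz}{z-b}+R(z)=0. \tag{2}$$

**Lemma 4.** *Suppose the level contains no source, $Q\in\mathbb Z$, and all $I_m,O_m\in2\mathbb Z_2$.*

*(a) The level has at most two nodes. If it has one, $Q$ is even. If it has two, $Q$ is odd and $v(z_1-z_2)=1$.*

*(b) Suppose there are integers $\eta,\eta'$ with $I_m\equiv2^m\eta$ and $O_m\equiv2^m\eta'\pmod{2^{m+1}}$ for all $m$. If the level has one node, then $Q\equiv2(\eta+\eta')\pmod4$. If it has two, then $Q\equiv-1\pmod 8$.*

*(c) If all $I_m,O_m\in2^{m+2}\mathbb Z_2$ and the level has two nodes, then $Q\equiv-1\pmod{16}$.*

*Proof.* The field of the points off the level is $(Q+R(z))/z$. Apply Lemma 3 to $1+2\mathbb Z_2$, and note that a single node satisfies $Q+R(z)=0$. This gives (a) and the first claim of (b).

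For two nodes, write $z_1+z_2=4\rho$ with $\rho\in\mathbb Z_2$. Equation (2) at $z_1$, and the sum of the equations at $z_1$ and $z_2$, read
$$Q+1+\frac{4\rho}{z_1-z_2}+R(z_1)=0,\qquad 2(Q+1)+R(z_1)+R(z_2)=0 .$$
The sum $z_1^m+z_2^m$ is divisible by 4 for odd $m\in\mathbb Z$, and is $2$ modulo $8$ for even $m$. In case (c) this gives $R(z_1)+R(z_2)\in32\mathbb Z_2$, as required.

In case (b) it gives
$$2(Q+1)\equiv8(\eta+\eta')(\rho+1)\pmod{16}.$$
Thus $4\mid Q+1$. The first equation, modulo 4, now gives $\rho\equiv\eta+\eta'\pmod 2$. So $(\eta+\eta')(\rho+1)$ is even, and $8\mid Q+1$. ∎

The next lemma is needed only for Theorem B.

**Lemma 5.** *Suppose $0$ is a source of charge $-1$. Suppose the only other points of positive valuation are two nodes with $v(z_1)=v(z_2)=\ell$ and $v(z_1-z_2)=\ell+1$. Put*
$$P_m=\sum_{v(b)\le0,\ b\ne\infty}q_bb^{-m}\qquad(m\ge1).$$
*If the $P_m$ lie in $2\mathbb Z_2$ and are all congruent modulo 4, then $P_2\equiv0\pmod{16}$.*

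*Proof.* Put $p_m=z_1^m+z_2^m$. The equations at $z_1$ and $z_2$ give
$$\frac{p_1}{z_1-z_2}=\sum_{m\ge1} P_mz_1^m,\qquad \sum_{m\ge1} P_mp_m=0 .$$
We have $v(p_2)=2\ell+1$, and $v(p_m)\ge2\ell+3$ for $m\ge3$.

Suppose all $P_m\in2^j\mathbb Z_2$. The first equation gives $v(p_1)\ge2\ell+1+j$. The second then gives $v(P_2)\ge\min(2j,j+2)$. Taking $j=1$ shows that $4\mid P_2$, so 4 divides every $P_m$. Now take $j=2$. ∎

## 5. Counting nodes

Fix an equilibrium from Proposition 2. There are two cases.

- In the *integral case*, $A,A'\in\mathbb Z$ and all charges are integers.
- In the *half-integral case*, exactly two sources have non-integral charge, and both are among $1,-1,\infty$. We move them to $0$ and $\infty$. In this case we call the sets $2^\ell\mathbb Z_2^\times$ *shells*.

### 5.1 The tree of balls

A *ball* is a set $B=c+2^j\mathbb Z_2\subset\mathbb Q_2$. It is the union of two *halves* $B_0,B_1$, and it is their *parent*. Shells are balls. Put
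$$B^+=\{b\in\overline{\mathbb Q}_2: v(b-c)>j-1\}.$$
Then $B^+\cap\mathbb Q_2=B$, and $B_0^+,B_1^+$ are disjoint subsets of $B^+$.

Let $f(B)$ be the number of sources in $B^+$. Call $B$ *loaded* if $f(B)>0$, and *free* otherwise. Put
$$\delta(B)=f(B)-f(B_0)-f(B_1).$$
The sources counted by $\delta(B)$ form a Galois-stable set with no element in $\mathbb Q_2$. So $\delta(B)\ne1$, and if $\delta(B)=2$ then the two sources have equal charge.

Call every ball *admissible* in the integral case. In the half-integral case, call a ball admissible if it is properly contained in a shell. For admissible $B$, the total charge $Q(B)$ of all points in $B^+$ is an integer. We call $B$ *even* or *odd* according to the parity of $Q(B)$. Free admissible balls are even.

Normalize an admissible ball to $\mathbb Z_2$ by an affine map. In the half-integral case we then have:

> **(H)** The finite source of non-integral charge has valuation at most $-2$. Its valuation is at most $-3$ unless the ball is a half of a shell.

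In both cases, Lemma 3 now shows that a free admissible ball contains at most two nodes.

A loaded admissible ball $B$ is one of three kinds:

- a *link*, if $\delta(B)=0$ and exactly one half is loaded;
- a *fork*, if $\delta(B)=0$ and both halves are loaded;
- a *knot*, if $\delta(B)\ge2$.

The nodes in a free half of $B$ are *attached* to $B$. The *neighbours* of $B$ are its parent and its loaded halves. A *chain* is a maximal sequence of links, each a half of the preceding one. All links in a chain have the same parity.

A link is *exceptional* in either of these situations:

- one of its neighbours is a knot or a shell;
- it is even, and one of its neighbours is a fork with an odd half.

Only the first and last links of a chain can be exceptional.

**Lemma 6.** *An odd link has 0 or 2 attached nodes, and an even link has 0 or 1. Suppose a non-exceptional link $B$, with loaded half $B_0$, has attached nodes. Then*
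$$Q(B_0)\equiv-1\pmod 8\ \text{ if $B$ is odd},\qquad Q(B_0)\equiv0\pmod4\ \text{ if $B$ is even}.$$
*In each chain, at most one non-exceptional link has attached nodes.*

*Proof.* Normalize a link to $B=\mathbb Z_2$ with $B_0=2\mathbb Z_2$. Level 0 consists exactly of the attached nodes, and its inner charge is $Q(B_0)$. Every term of $I_m$ and $O_m$ has positive valuation, using (H) in the half-integral case. So $I_m,O_m\in2\mathbb Z_2$, and Lemma 4(a) gives the first assertion.

Now let $B$ be non-exceptional. Since $\delta(B_0)=0$, each point of positive valuation has $v(b)>1$ or $v(b-2)>1$. Put $\eta=Q(2+4\mathbb Z_2)$. Then $I_m-2^m\eta$ lies in $\mathbb Q_2$ and has valuation greater than $m$. So $I_m\equiv 2^m\eta\pmod{2^{m+1}}$.

The parent of $B$ also has $\delta=0$, so all points of valuation $-1$ lie in $(\frac12+\mathbb Z_2)^+$. In the same way, $O_m\equiv2^m\eta'\pmod{2^{m+1}}$ with $\eta'=Q(\frac12+\mathbb Z_2)$. Here, by (H), a source of non-integral charge contributes a term of valuation at least $3m-1\ge m+1$.

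If $B$ is even, then each neighbour is an even link or a fork with even halves, so $\eta$ and $\eta'$ are even. Lemma 4(b) now gives both congruences.

Between successive links of a chain that have attached nodes, $Q(B_0)$ changes by 4 in an odd chain and by 2 in an even chain. So two such links cannot both be non-exceptional. The non-exceptional links of a chain are consecutive, and the last assertion follows. ∎

**Lemma 7.** *(a) In the integral case, if there are $f$ finite sources, then there are at most $(9f-5)/2$ nodes.*

*(b) In the half-integral case, a loaded half $C$ of a shell contains at most $(9f(C)-1)/2$ nodes.*

*Proof.* In (a), consider the tree of all loaded balls. In (b), consider the tree of loaded balls contained in $C$, and put $f=f(C)$. Every node to be counted is attached to a link or a knot of this tree.

Suppose $r$ of the $f$ sources lie in $\mathbb Q_2$. Let the tree have $\phi$ forks, and $k_j$ knots with exactly $j$ loaded halves. Each maximal descending path either shrinks to one of the $r$ sources or ends at a knot with no loaded half. Hence
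$$\phi+k_2=r+k_0-1,\qquad f=r+\sum_{\text{knots}}\delta .$$
Counting chains by their lower ends, there are at most $r+\phi+k_0+k_1+k_2$ of them.

Consider a chain with $x\le2$ exceptional links. By Lemma 6, it has at most $2+2x$ attached nodes if it is odd, and at most $1+x\le2+x/2$ if it is even. So it suffices to allow 2 for each chain, 2 for each odd exceptional link, and $\frac12$ for each even exceptional link.

Assign the allowance of each exceptional link to a neighbour that makes it exceptional. Also assign to each knot the number of nodes attached to it.

- A fork receives at most $\frac12$. Indeed $Q(B)=Q(B_0)+Q(B_1)$, so if a half is odd then exactly one of these three numbers is even.
- A knot with $j$ loaded halves receives at most $2(j+1)+2(2-j)=6$.
- A knot with $j=0$ and $\delta=2$ is even, so it receives at most $\frac12+4=\frac92$.
- In (b), the shell receives at most 2.

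Chains and forks together account for at most
$$2(r+\phi+k_0+k_1+k_2)+\tfrac12\phi\ \le\ \tfrac12(9r-5)+\tfrac92k_0+2k_1 .$$
Distribute the last two terms among the corresponding knots. The total for a knot is then at most $9$ if $j=0$ and $\delta=2$, at most $\frac{21}2$ if $j=0$ and $\delta\ge3$, and at most $8$ if $j\ge1$. In each case this is at most $\frac92\delta$. Summing gives $(9f-5)/2$, with 2 more in case (b). ∎

### 5.2 Shells, and the proof of Theorem C

**Lemma 8.** *Let $U$ be a shell with $\delta(U)=0$ and halves $C,C'$, where $C'$ is free. Then $C'$ contains at most one node, and it contains none if $C$ is even. In particular, a free shell contains no nodes.*

*Proof.* Normalize $U=\mathbb Z_2$ and $C'=2\mathbb Z_2$. Apart from the nodes in $C'$, the finite points are of three kinds: the points of $C^+$, points of integral charge with valuation at most $-1$, and one source of non-integral charge with valuation $-1$. Their field on $C'$ is therefore a series $g(z)=\sum_{m\ge0} g_mz^m$ with
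$$g_m\in\mathbb Z_2,\qquad g_0\equiv Q(C)+1,\qquad g_1\equiv Q(C)\pmod 2 .$$

If $C$ is odd, then $g$ takes values in $2\mathbb Z_2$ on $C'$, and Lemma 3 excludes two nodes.

If $C$ is even, then $g_0$ is a unit and $g(z)\equiv g_0\pmod4$ on $C'$. One node would require $g(z)=0$, and two would require $g(z_1)+g(z_2)=0$. Both are impossible. ∎

**Proposition 9.** *Suppose there are $m$ sources besides the original $1,-1,\infty$. In the integral case, $n\le(9m+13)/2$. In the half-integral case, each shell $U$ contains at most $5f(U)$ nodes, and $n\le5m+5$.*

*Proof.* The integral case is Lemma 7(a) with $f=m+2$.

Let $U$ be a shell. A loaded half $C$ contains at most $5f(C)$ nodes, and a free half contains at most 2. This proves the bound for $U$ if both halves are loaded or if $\delta(U)\ge2$. If $U$ is free, use Lemma 8. In the remaining case, Lemmas 7(b) and 8 give at most $(9f(U)-1)/2+1\le5f(U)$ nodes.

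The sets $U^+$ are disjoint and avoid $0$ and $\infty$, so $\sum_Uf(U)\le m+1$. ∎

Theorem C is trivial if $e>n$. Otherwise it follows from Propositions 2 and 9, since $m\le e$. **This proves Theorems C and A.**

## 6. Sharp configurations: proof of Theorem B

By [BD], there is no tight $t$-design with $t\ge12$ and $d\ge3$. This excludes $(s,t)=(6,12)$, so it suffices to prove $s\le6$.

Suppose $s\ge7$. Then $X$ is not tight, so $t=2s-1$ and $X$ is not antipodal. Since $t\ge s-1$, the set $X$ is distance invariant [DGS]. Hence $-1$ is not an inner product. By Proposition 1, the inner products are rational.

Put $k=(d-1)/2$. As in Section 2, Proposition 2 applies with $n=s$, $e=1$ and $(A,A')=(k+1,k)$. If $1,-1,\infty$ were the only sources, Proposition 9 would give $s\le6$. So there is a fourth source $a\in\mathbb Q\setminus\{\pm1\}$, and the charges are
$$q_1=k+1,\qquad q_{-1}=k,\qquad q_a=-1,\qquad q_\infty=2-2s-2k .$$
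These four subscripts always refer to the original coordinate $x$.

### 6.1 Odd $d$

Here $k\in\mathbb Z$. Let $\varepsilon\in\{\pm1\}$ be the one with $q_\varepsilon$ odd, and use the coordinate $z=(x-a)/(x-\varepsilon)$. The charge at $z=0$ is $-1$. All finite nonzero points lie in $\mathbb Q_2$ and have even charge. So on every level, $Q$ is odd and $I_m,O_m\in2^{m+1}\mathbb Z_2$.

Give a nonempty level the letter $\mathsf S$ if it contains a source, and the letter $\mathsf N$ otherwise. Reading the levels in order of decreasing valuation gives a word with one or two letters $\mathsf S$. By Lemma 4, an $\mathsf N$-level has exactly two nodes and has $Q\equiv-1\pmod8$. Passing such a level increases $Q$ by 4. Therefore:

**(i)** *The word does not contain $\mathsf{NN}$.*

**(ii)** *The word does not begin with $\mathsf{NSN}$.*

To prove (ii), suppose the word begins with $\mathsf{NS}$. Scale so that this $\mathsf S$ is level 0, and let $\Lambda$ be its total charge. In Lemma 5, all $P_m\equiv\Lambda\pmod4$, and $P_2\equiv\Lambda\pmod8$. Hence $8\mid\Lambda$. The next nonempty level has $Q=3+\Lambda\equiv3\pmod8$, so it is not an $\mathsf N$-level.

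**(iii)** *A level with $j\in\{1,2\}$ sources has at most $2j$ nodes. If it has one source $b$ and two nodes, then $16\mid q_b$.*

To prove (iii), scale to level 0. All balls contained in $\mathbb Z_2^\times$ are even, and none is a knot. Their links form at most $2j-1$ chains, and only $\mathbb Z_2^\times$ itself can be an exceptional link. Lemma 6 gives at most $2j$ nodes.

If $j=1$ and there are two nodes, then exactly one of them, $z_2$, is attached to $\mathbb Z_2^\times$. So $v(z_2-b)=1$ and $v(z_1-b)\ge2$. Adding the two equations (2) gives
$$q_b\left(\frac{z_1}{z_1-b}+\frac{z_2}{z_2-b}\right)=-2(Q+1)-R(z_1)-R(z_2)\in4\mathbb Z_2 .$$
The bracket has valuation at most $-2$, so $16\mid q_b$. This proves (iii).

Since $s\ge7$, (iii) forces at least two letters $\mathsf N$. By (i) and (ii), the word is $\mathsf{NSSN}$ or $\mathsf{SNSN}$. Thus $s\in\{7,8\}$.

The last level satisfies $Q+4+q_\varepsilon=2$, so $q_\varepsilon\equiv-1\pmod8$. Hence $k\equiv-1$ or $-2\pmod8$, and $q_\infty\equiv4-2s$ or $6-2s\pmod{16}$. For $s\in\{7,8\}$ this is nonzero modulo 16. By (iii), the level of the source $x=\infty$ has at most one node.

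It follows that $s=7$, that this level has one node, and that the level of the source $x=-\varepsilon$ has two. By (iii), $16\mid q_{-\varepsilon}$. This forces $k\equiv-1\pmod{16}$, and so $q_\infty\equiv6\pmod{16}$. The two $\mathsf S$-levels therefore have total charges $8$ and $4$ modulo 16, in some order.

Every level now has total charge divisible by 4, and its points have even charges. Hence
$$\sum_{v(b)=\ell}q_b\,(b/2^\ell)^m\in4\mathbb Z_2\qquad\text{for all }\ell,m\in\mathbb Z. \tag{3}$$

If the word is $\mathsf{NSSN}$, then (3) sharpens the congruence in the proof of (ii) to $P_2\equiv\Lambda\pmod{16}$. As $\Lambda\equiv4$ or $8\pmod{16}$, this contradicts Lemma 5.

If the word is $\mathsf{SNSN}$, then by (3), Lemma 4(c) applies to the first $\mathsf N$-level. But its inner charge is $3$ or $7$ modulo 16. This is again a contradiction.

### 6.2 Even $d$

Now $q_{\pm1}$ are non-integral and $q_\infty$ is odd. We use the shells of the coordinate $u=(1-x)/(1+x)$. The shell $U=\mathbb Z_2^\times$ has two halves:

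- $C_0$, corresponding to $x\in2\mathbb Z_2$;
- $C_\infty$, corresponding to $v(x)<0$ or $x=\infty$.

Points of the other shells have $v(x)=0$. We distinguish three cases according to $v(a)$.

**Case 1: $v(a)=0$.** Then $f(U)=1$, so $U$ contains at most five nodes. We show that at most one node lies outside $U$.

Write
$$F(x)=\prod_{i=1}^s(x-x_i)=\sum_{j=0}^s\varphi_j(1-x)^j(1+x)^{s-j}.$$
The $u$-coordinates of the nodes are the zeros of $\sum\varphi_ju^j$. Rescale $F$ so that the $\varphi_j$ are coprime integers. With $(y)_j$ denoting the rising factorial, put $c_j=2^s(A)_j(A')_{s-j}\varphi_j$. This is an odd multiple of $\varphi_j$.

The quadrature formula is exact up to degree $2s-2$. So $F$ is orthogonal, for its weight, to $(1-x)^i(1+x)^{s-2-i}$ for $0\le i\le s-2$. By the beta integral, this says
$$\sum_jc_j\,\pi_i(j)=0,\qquad\text{where }\pi_i(y)=(A+y)_i\,(A'+s-y)_{s-2-i}.$$
The $\pi_i$ form a basis of the polynomials of degree at most $s-2$. Indeed, for $0\le l\le s-2$ we have $\pi_i(-A-l)=0$ exactly when $l<i$.

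Hence $(u-1)^{s-1}$ divides $\sum c_ju^j$. It therefore divides $\sum\varphi_ju^j$ modulo 2. The latter polynomial is primitive and splits over $\mathbb Q$, so at least $s-1$ of its zeros lie in $U$. Thus $s\le6$, a contradiction.

**Case 2: $v(a)>0$.** By Lemma 8, all nodes lie in $U$. In each half of $U$, the loaded balls form a single odd chain, and only its first link is exceptional. By Lemma 6, each half contains 0, 2 or 4 nodes.

Since $s\ge7$, each half contains four nodes: two attached to its first link, and two attached to a non-exceptional link. Lemma 6, applied in $C_\infty$, gives $q_\infty\equiv-1\pmod8$.

Make an affine change of $u$ that sends the source $a$ to $0$ and $C_0$ to $\mathbb Z_2$. We are then in the situation of Lemma 5. The contributions to $P_m$ are as follows.

| Points | Valuation | Contribution to $P_m$ | Contribution to $P_2$ mod 16 |
|---|---|---|---|
| the two nodes attached to $C_0$ | $0$ | in $4\mathbb Z_2$ | $4$ |
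| the points of $C_\infty$, of total charge $q_\infty+8$ | $-1$ | in $2^m\mathbb Z_2^\times$ | $-4$ |
| the source $x=1$ | $-2$ | in $2^{2m-1}\mathbb Z_2^\times$ | $8$ |

So all $P_m\in4\mathbb Z_2$, while $P_2\equiv8\pmod{16}$. This contradicts Lemma 5.

**Case 3: $v(a)=-h<0$.** Now $C_\infty$ is even. By Lemma 8, all nodes have $v(x)<0$.

First use the coordinate $x$, and consider a level $-j$ with $1\le j\le h-1$. It contains no source. Its inner charge is $d$ plus twice a number of nodes, so it is even. After scaling, the sources $\pm1$ contribute $2^{jm}(k+1+(-1)^mk)\in2^{jm}\mathbb Z$ to $I_m$. The source $a$ contributes an element of $2^{(h-j)m}\mathbb Z_2$ to $O_m$. By Lemma 4(a), the level has at most one node.

If $2\le j\le h-2$, then Lemma 4(b) applies with $\eta=\eta'=0$, so a node requires $4\mid Q$. Passing a node changes $Q$ by 2. Hence these levels contain at most one node in total. We conclude:

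> There are at most three nodes with $v(x)>-h$. If there are three, then $h\ge4$.

Next use the coordinate $z=2^h(x-a)$. Level 0 consists of the nodes just counted and the images $b_\pm$ of the sources $\pm1$. No other level contains a source. Since $b_+-b_-=2^{h+1}$,
$$(k+1)b_+^m+kb_-^m\equiv d\,b_+^m\pmod{2^h}\qquad(m\in\mathbb Z). \tag{4}$$
In particular, the left side lies in $2\mathbb Z_2$. So on every other level, $Q$ is odd and $I_m,O_m\in2^{m+1}\mathbb Z_2$.

Form the word as in Section 6.1. As there, each $\mathsf N$-level has two nodes and $Q\equiv-1\pmod 8$, and (i) holds. Since $s\ge7$, the word is $\mathsf{NSN}$, the $\mathsf S$-level has three nodes, and $h\ge4$.

Let $\Lambda$ be the total charge of level 0. By (4), all $P_m\equiv\Lambda\pmod4$, and $P_2\equiv\Lambda\pmod8$. Lemma 5 gives $8\mid\Lambda$. So the last level has $Q=3+\Lambda\equiv3\pmod8$, a contradiction.

This proves Theorem B. ∎

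**Remark.** Theorem C also bears on the problem studied in [BKN]. They show that an $m$-stiff configuration in $S^{d-1}$, $d\ge3$, forces the zeros $x$ of the Gegenbauer polynomial $P_m^{(\alpha,\alpha)}$ to have rational squares. For the positive zeros, the numbers $2x^2-1$ are the Gauss nodes of a Jacobi weight with $\beta=\pm\frac12$ [Sz, §4.1]. Theorem C with $e=0$ gives $\lfloor m/2\rfloor\le5$. So $m\le11$ for every $d\ge3$.
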